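\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym}
\usepackage[hyperfootnotes=false]{hyperref}
\usepackage{fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}


\begin{document}

\baselineskip=17pt

\title{Projective planes with no large arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{arcs, translation planes, containers, lemma of tangents}

\begin{abstract}
An arc in a projective plane is a set of points which meets every line at most twice. The Desarguesian plane of order $q$ has arcs of size $q+1$, and Bhowmick and Roche-Newton showed that it has $2^{(1+o(1))q}$ arcs in total. We prove that, for other planes, both statements can fail by a constant factor. There is an absolute constant $c>0$ such that, whenever $q$ is the square of a large prime, some projective plane of order $q$ has no arc with more than
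\[
(1-c)q
\]
points, and has at most $2^{(1-c)q}$ arcs in total.

The main step is an algebraic container theorem. If $q=p^2$, then a set of about $q$ points of $\F_q^2$, almost all of whose pairs span lines containing no third point of the set, lies almost entirely on one surface of bounded degree in $\F_p^4$.
\end{abstract}

\maketitle

\section{Introduction}

In 1947, Bose \cite{Bose} observed that a set with no three collinear points in a projective plane of order $q$ has at most $q+2$ elements, and at most $q+1$ if $q$ is odd. Such a set is called an \emph{arc}, and an arc of size $q+1$ is an \emph{oval}. In a Desarguesian plane the conics are ovals, and Segre \cite{Segre} proved that for odd $q$ there are no others. It is an old problem to decide whether comparably large arcs exist in every finite plane. Ovals have been constructed in many non-Desarguesian planes (see \cite{BKNS} and \cite{BHJ}), while a computer search of Penttila, Royle and Simpson \cite{PRS} found planes of order $16$ with none. For odd order, the existence of ovals in every plane is recorded as unknown in \cite{BB}. The lower bounds that hold for all planes have the shape $q^{1/2+o(1)}$, see \cite{KV}.

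Let $\cA(\Pi)$ be the family of all arcs in a plane $\Pi$ of order $q$, and let $M(\Pi)$ be the size of its largest member. Bhowmick and Roche-Newton \cite{BRN} proved that $\F_q^2$ contains $2^{(1+o(1))q}$ arcs. Their bounds for arcs of a given size were extended by Chen, Liu, Nie and Zeng \cite{CLNZ} and by Nenadov \cite{Nen}. The upper bound in \cite{BRN} uses only incidence properties of points and lines, whereas the matching lower bound needs a conic. It is natural to ask whether the estimates
\begin{equation} \label{question}
M(\Pi)=(1+o(1))q, \qquad |\cA(\Pi)|=2^{(1+o(1))q}
\end{equation}
nevertheless hold in every plane. Our main result shows that the first one does not.

\begin{Theorem} \label{thm:main1}
There is an absolute constant $c>0$ with the following property. Let $p$ be a sufficiently large prime and let $q=p^2$. Then there are at least $2^{c\sqrt q}$ pairwise non-isomorphic projective planes $\Pi$ of order $q$ such that
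\[
M(\Pi) \leq (1-c)q.
\]
\end{Theorem}

In particular these planes have no ovals, but the point of the theorem is that the gap is linear in $q$. As far as we know, no infinite family of planes with such a gap was known. We also show that the two estimates in \eqref{question} are equivalent, so that the second fails too.

\begin{Theorem} \label{thm:main2}
Every projective plane $\Pi$ of order $q$ satisfies
\[
2^{M(\Pi)} \leq |\cA(\Pi)| \leq 2^{(1+o(1))q} \left( \frac78 \right)^{(q-M(\Pi))/3}.
\]
In particular, the planes of Theorem \ref{thm:main1} have at most $2^{(1-c/20)q}$ arcs when $p$ is large.
\end{Theorem}

Our planes are subregular translation planes in the sense of Bruck \cite{Bruck}. They are obtained from $\F_q^2$ by changing the lines whose slopes lie on certain disjoint circles. The position of the circles matters. Concentric circles give the Andr\'e planes, and we show in Proposition \ref{prop:andre} that each of these contains an arc of size $q-\sqrt q+1$.

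A large arc in one of our planes need not be an arc of $\F_q^2$, but most of its pairs still span a line of $\F_q^2$ with no third point of the set. The bulk of the paper is devoted to describing such sets. We identify $\F_{p^2}^2$ with $\F_p^4$ by a fixed linear isomorphism.

\begin{Theorem} \label{thm:structure}
There is an absolute constant $D$ such that for every $\epsilon>0$ there is $\delta>0$ for which the following holds. Let $p$ be a sufficiently large prime, let $q=p^2$, and let $A \subset \F_q^2$ with $|A| \leq q$. Suppose that at least $(1-\delta)q^2/2$ lines meet $A$ in exactly two points. Then some absolutely irreducible surface $\Sigma \subset \mathbb A^4$, defined over $\F_p$ and of degree at most $D$, contains at least $(1-\epsilon)q$ points of $A$.
\end{Theorem}

For comparison, Voloch \cite{Vol} proved that when $q$ is prime, every arc with more than $\frac{44}{45}q+\frac89$ points lies on a conic. When $q=p^2$, Ball and Lavrauw \cite{BL} reached the same conclusion for arcs with at least $q-\sqrt q+4$ points. Kestenband's arcs \cite{Kes} of size $q-\sqrt q+1$ show that conics do not suffice much below this size. Both conics and Kestenband's arcs lie on surfaces of degree at most four in $\F_p^4$.

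We use Theorem \ref{thm:structure} much as the hypergraph containers are used in \cite{BRN}. Its advantage is that there are only $p^{O(1)}$ surfaces to consider. The argument has three parts.
\begin{itemize}
    \item We attach to $A$ a curve in the dual plane with very many rational points. For arcs this is Segre's envelope \cite{Segre2}. The lemma of tangents on which it rests was applied to sets other than arcs by Ball and Csajb\'ok \cite{BC}. We combine that lemma with rational interpolation, in the spirit of Polishchuk and Spielman \cite{PS}.
    \item As in Voloch's work, the St\"ohr--Voloch theorem forces this curve to have contact of order at least $p$ with its osculating conics. The main new step is to exploit this when the degree of the curve is linear in $q$. An auxiliary polynomial, in the style of Stepanov's method, yields an algebraic relation between the points of $A$ and their conjugates, and the Hodge index theorem bounds its degree.
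    \item A monodromy argument shows that almost every circle creates many collinear triples on a given surface. A bounded number of circles therefore deals with all of the surfaces at once.
\end{itemize}

The constant $c$ is very small and we do not compute it. The method says nothing about even orders, and it leaves open whether there are planes with $M(\Pi)=o(q)$.

\section{Point counting and supersaturation}

\subsection{Statement of the point counting theorems}

Throughout, $p$ is a large prime and $\F$ is an algebraic closure of $\F_p$. Except where we discuss an arbitrary plane, $q=p^2$. For $x \in \F_q$ we write $\bar x=x^p$, $\N(x)=x\bar x$ and $\Tr(x)=x+\bar x$.

We use the Lang--Weil estimates \cite{LW} in the following form. The \emph{complexity} of a constructible set is a bound for the ambient dimension and for the number and degrees of the polynomials defining it.

\begin{Theorem}[Lang--Weil] \label{thm:LW}
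A constructible set over $\F$ of dimension $k$ has $O(p^k)$ points with coordinates in $\F_p$. An absolutely irreducible quasi-projective variety of dimension $k$ defined over $\F_p$ has $p^k+O(p^{k-1/2})$ such points. The implied constants depend only on the complexity.
\end{Theorem}

We also need a special case of \cite[Theorem 2.13]{SV}.

\begin{Theorem}[St\"ohr--Voloch] \label{thm:SV}
Let $p>5$, and let $C$ be an absolutely irreducible plane curve of degree $d \geq 3$ defined over $\F_q$, with affine coordinates $m,t$ and function field $K=\F(C)$. If $1,m,t,m^2,mt,t^2$ are linearly independent over $K^p$, then $C$ has at most
\[
3d^2+\tfrac25 (q+5)d
\]
smooth $\F_q$-rational points.
\end{Theorem}

Indeed, the hypothesis says that the Wronskian of the six monomials is non-zero. So the linear series cut out by conics, which has dimension $5$ and degree $2d$, has orders $0,1,\dots,5$. Its Frobenius orders are $0$ and four of the others, and have sum at most $14$. The bound in \cite{SV} is then at most $\frac15(14d(d-3)+2d(q+5))$.

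\subsection{Supersaturation on surfaces}

Let $\mathcal S_D$ be the family of absolutely irreducible surfaces in $\mathbb A^4$ which are defined over $\F_p$, have degree at most $D$, and do not lie in a hyperplane. Each of them is cut out by polynomials over $\F_p$ of degree at most $D$, and so
\begin{equation} \label{fewsurfaces}
|\mathcal S_D| \leq p^{D'}, \qquad D'=\binom{D+4}{4}^2.
\end{equation}
Put $\kappa=1/(2D^3)$. We say that a two-dimensional subspace $L \subset \F_p^4$ is \emph{good} for $\Sigma \in \mathcal S_D$ if at least $\kappa p^2$ cosets of $L$ contain three or more points of $\Sigma(\F_p)$.

\begin{Lemma} \label{lem:super}
Suppose that $p$ is sufficiently large with respect to $D$, and let $\Sigma \in \mathcal S_D$. Then all but $O_D(p^3)$ two-dimensional subspaces of $\F_p^4$ are good for $\Sigma$.
\end{Lemma}

\begin{proof}
Let $\Sigma \subset \mathbb A^4$ be an irreducible surface over any algebraically closed field, not contained in a hyperplane. For a two-dimensional subspace $L$, let $X_L$ be the variety of ordered triples of distinct points of $\Sigma$ lying in one coset of $L$. Call $L$ \emph{admissible} if every coset of $L$ meets $\Sigma$ in a finite set and $X_L$ has exactly one irreducible component of dimension two.

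\begin{Claim} \label{claim:monodromy}
Over $\mathbb C$, a general $L$ is admissible.
\end{Claim}

\begin{proof}[Proof of Claim]
We adapt the proof of the uniform position theorem \cite[Chapter III]{ACGH}. The closure of $\Sigma$ meets the hyperplane at infinity in a curve, and the line at infinity of a general $L$ misses this curve. The projection $\pi:\Sigma \to \mathbb C^4/L$ is therefore finite of degree $k=\deg \Sigma$, and $k \geq 3$ because $\Sigma$ spans $\mathbb A^4$. The two-dimensional components of $X_L$ correspond to the orbits of the monodromy group of $\pi$ on ordered triples of distinct points. We show that this group is doubly transitive and contains a transposition, so that it is $S_k$.

The secant variety of a non-degenerate surface in $\mathbb P^4$ is the whole space. By Terracini's lemma, the tangent planes at two general points of $\Sigma$ span $\mathbb P^4$. This says that the map
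\[
\{(s,s') \in \Sigma^2 : s \neq s'\} \to \mathbb P^3, \qquad (s,s') \mapsto [s-s']
\]
has surjective differential at a general point, and so it is dominant. By Bertini's theorem \cite[Theorem 3.3.1]{Laz}, the preimage of a general line $\mathbb P(L)$ is irreducible. This preimage consists of the pairs of distinct points in a fibre of $\pi$, which gives double transitivity.

Next, let $H$ be a general affine hyperplane and let $L$ be general among the subspaces parallel to $H$. Then $\Gamma=\Sigma \cap H$ is an irreducible curve of degree $k$. Its tangent planes in $H$ form an irreducible surface $\Gamma^*$ in the dual projective space. A general such plane meets $\Gamma$ in $k-1$ smooth affine points, with multiplicity two at one of them. The planes of $H$ parallel to $L$ form a general line through the point of the dual space which represents the plane at infinity. Now $\Gamma^*$ is not a cone with this point as vertex, since biduality would then place $\Gamma$ at infinity. So our line contains a general point of $\Gamma^*$. A small loop in $H/L$ around the corresponding fibre acts as a transposition.
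\end{proof}

The surfaces of degree at most $D$, in all characteristics, occur among the fibres of a single family of finite type over $\mathbb Z$, parametrised by the coefficients of their equations. Dimension and the number of geometric components of each dimension are constructible in families \cite[\S 9]{EGA}. Hence the parameters giving an irreducible surface, not in a hyperplane, for which a general $L$ is not admissible form a constructible set. By Claim \ref{claim:monodromy} this set has no point of characteristic zero, so it lies over finitely many primes. For larger $p$ and $\Sigma \in \mathcal S_D$, the inadmissible $L$ form a constructible set of bounded complexity and dimension at most three. Only $O_D(p^3)$ of them are defined over $\F_p$.

If $L$ is admissible and defined over $\F_p$, then the unique two-dimensional component of $X_L$ is also defined over $\F_p$. It has at least $p^2/2$ rational points by Theorem \ref{thm:LW}. A coset of $L$ contains at most $D$ points of $\Sigma$, and so accounts for at most $D^3$ of these triples. Therefore $L$ is good.
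\end{proof}

\section{Algebraic containers for large arcs}

In this section we prove Theorem \ref{thm:structure}. Let $A$ be as in its statement and write $\delta=\eta^2$. All implied constants in this section are absolute. We assume that $\eta$ is small with respect to these constants and that $p$ is large with respect to $\eta$.

\subsection{Basic properties of the tangent functions}

We work in the dual projective plane over $\F$, with coordinates $(m:t:z)$, and \emph{rational} means $\F_q$-rational. A point $a=(x_a,y_a) \in A$ corresponds to the line $L_a$ defined by the form
\[
\ell_a=t+x_am-y_az.
\]
Let $\nu(P)$ be the number of $a \in A$ with $P \in L_a$, and call $P$ a \emph{node} if $\nu(P)=2$. Every point with $\nu(P)\geq 2$ is rational. There are at least $(1-\eta^2)q^2/2$ nodes, and $\sum_P \nu(P)(\nu(P)-1)=|A|(|A|-1) \leq q^2$. It follows that $|A| \geq (1-\eta^2)q$ and
\begin{equation} \label{rich}
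\sum_{\nu(P) \geq 3} \nu(P)^2 \leq 2\eta^2q^2.
\end{equation}
Let $s_a<q$ be the number of nodes on $L_a$, so that $\sum_a(q-s_a) \leq \eta^2q^2$. Put $\tau=\lceil \eta q \rceil$ and $A_0=\{a \in A: s_a \geq q+1-\tau\}$. Then $|A \setminus A_0| \leq \eta q$.

The \emph{tangent function} of $a$ is the restriction to $L_a$ of
\[
f_a=\frac{m^qz-mz^q}{\prod_{b \in A \setminus \{a\}} \ell_b}.
\]
It is homogeneous of degree $h=q+2-|A|$ in the coordinates $m,z$ of $L_a$. The numerator has a simple zero at each rational point of $L_a$, and therefore
\begin{equation} \label{order}
\ord_P f_a= \begin{cases} 2-\nu(P) & \text{if $P\in L_a$ is rational,} \\ 0 & \text{otherwise.} \end{cases}
\end{equation}
Suppose that the vector $Z$ represents a node $L_a \cap L_b$. The factor $\ell_b$ of $f_a$ may be replaced by $\ell_b-\ell_a$, which divides the numerator. The factor $\ell_a$ of $f_b$ may be replaced by $\ell_a-\ell_b$. All other factors are common to the two functions and are non-zero at $Z$. This gives Segre's lemma of tangents in the form
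\begin{equation} \label{segre}
f_a(Z)=-f_b(Z) \neq 0.
\end{equation}

\begin{Lemma} \label{lem:interp}
There exist coprime non-zero forms $U,V \in \F[m,t,z]$ of degree at most $11\tau$, and a set $A_1 \subset A$ with $|A \setminus A_1|=O(\eta q)$, such that
\begin{itemize}
\item for all $a \in A_1$, we have $\ell_a \nmid UV$ and $U/V=f_a^2$ on $L_a$;
\item $UV$ is not a square.
\end{itemize}
\end{Lemma}

\begin{proof}
For $a \in A_0$, write $f_a=u_a/v_a$ with $u_a,v_a$ coprime binary forms. By \eqref{order}, $\deg u_a \leq q+1-s_a \leq \tau$, and in particular $h \leq \tau$. We look for forms $U$ and $V$ of degrees $9\tau+2h$ and $9\tau$ such that
\begin{equation} \label{interp}
Uv_a^2-Vu_a^2=0 \quad \text{on } L_a
\end{equation}
for all $a \in A_0$. The left side is a binary form of degree at most $11\tau$. Impose these conditions one line at a time. The $i$th line meets all but at most $\tau-2$ of the other lines in nodes. By \eqref{segre}, the earlier conditions already force the left side of \eqref{interp} to vanish at $i+1-\tau$ or more points of this line. So it contributes at most $\max\{0,12\tau-i\}$ new linear conditions. The total is at most $72\tau^2$, while there are more than $81\tau^2$ unknowns. Hence there is a non-zero solution.

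If one of $U,V$ were zero, the other would vanish on $|A_0|>11\tau$ lines and would be zero too. So both are non-zero. Obtain $A_1$ from $A_0$ by deleting the at most $22\tau$ points with $\ell_a \mid UV$, and then cancel the common factor of $U$ and $V$. This gives the first property.

Suppose that $UV$ is a square. Then $U=U_1^2$ and $V=V_1^2$, and $U_1/V_1=\sigma_af_a$ on $L_a$ for some signs $\sigma_a$. Let $L_a \cap L_b$ be a node with $a,b \in A_1$ which is not a common zero of $U$ and $V$. By \eqref{order} neither form vanishes there, and \eqref{segre} gives $\sigma_a=-\sigma_b$. There are at most $121\tau^2$ common zeros, so $(1/2-O(\eta))q^2$ pairs in $A_1$ have opposite signs. This is impossible, since at most $q^2/4$ pairs can do so.
\end{proof}

\subsection{A first structure lemma: the envelope}

We write $I_P$ for intersection multiplicity at $P$. The affine part of the dual plane is given by $z=1$.

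\begin{Lemma} \label{lem:envelope}
There exist an irreducible curve $C$ of degree $d$, with $2 \leq d =O(\eta q)$, and a set $\mathcal P$ of smooth rational affine points of $C$, such that
\begin{itemize}
\item $|\mathcal P| \geq (1-O(\eta))qd/2$;
\item each $P \in \mathcal P$ lies on exactly one line $L_a$ with $a \in A$, and $I_P(C,L_a)=2$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $W$ be the product of the irreducible factors of odd multiplicity in $UV$, and let $w=\deg W$, so that $1 \leq w \leq 22\tau$. For $a \in A_1$, the restriction of $UV$ to $L_a$ is a non-zero square. Hence $I_P(W,L_a)$ is even for every $P$. In particular, a line $L_a$ with $a\in A_1$ which passes through a smooth point of $W$ is the tangent there, and the component through that point is not a line.

Consider the points $P$ of $W$ which lie on some $L_a$ with $a \in A_1$. Call $P$ \emph{clean} if it is a smooth affine point of $W$, $\nu(P)=1$, and $P$ is not a common zero of $U$ and $V$. Call it \emph{dirty} otherwise. For $a \in A_1$ and $P \in L_a$ we have
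\begin{equation} \label{UV}
I_P(U,L_a)-I_P(V,L_a)=2\ord_P f_a.
\end{equation}
At a clean point, exactly one term on the left is non-zero. It then follows from \eqref{order} that $P$ is rational and $I_P(W,L_a)=I_P(U,L_a)=2$.

We now bound the contribution of the dirty points to
\begin{equation} \label{bezoutsum}
\sum_{a \in A_1}\sum_P I_P(W,L_a)=|A_1|w.
\end{equation}
Let $\gamma$ be a branch of $W$ centred at $P$, with multiplicity $\mu_\gamma$ and valuation $v_\gamma$. One of the forms $U,V$, say $Y$, vanishes identically on $\gamma$. Let $X$ be the other one and put $b_\gamma=v_\gamma(X)$. By B\'ezout's theorem, the sum of $b_\gamma$ over all branches is at most $11\tau w$. We claim that
\begin{equation} \label{branch}
v_\gamma(\ell_a) \leq b_\gamma+2\nu(P)
\end{equation}
whenever $a \in A_1$ and $P \in L_a$. Write $I=I_P(X,L_a)$. By \eqref{order} and \eqref{UV},
\[
v_\gamma(\ell_a) \leq I_P(Y,L_a) \leq I+2\nu(P).
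\]
In local coordinates $(s,\ell_a)$ at $P$, the form $X$ lies in the ideal $(\ell_a,s^I)$, and so $b_\gamma \geq \min\{v_\gamma(\ell_a),I\}$. Together these inequalities give \eqref{branch}.

All lines through $P$ but one have valuation $\mu_\gamma$ on $\gamma$. Hence $\sum_{a \in A_1}v_\gamma(\ell_a) \leq 3\nu(P)\mu_\gamma+b_\gamma$. If $\mu_P$ is the multiplicity of $W$ at $P$, it follows that the dirty points contribute at most
\[
11\tau w+3\sum_{P \text{ dirty}} \nu(P)\mu_P
\]
to \eqref{bezoutsum}. We split the last sum into three parts.
\begin{itemize}
\item Since $W$ is reduced, $\sum_P \mu_P(\mu_P-1) \leq w^2$. So the singular points with $\nu(P) \leq 2$ contribute at most $2w^2$. By \eqref{rich} and the Cauchy--Schwarz inequality, the other singular points contribute at most $2\eta qw$.
\item At a smooth point with $\nu(P) \geq 2$, at least half of the lines come from $A \setminus A_1$. Each of those lines meets the non-linear components of $W$ at most $w$ times. So these points contribute at most $2|A \setminus A_1|w$.
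\item The remaining dirty points have $\nu(P)=\mu_P=1$. At most $11\tau w$ of them are common zeros of $U$ and $V$, and at most $w$ lie on $z=0$.
\end{itemize}
Each contribution is $O(\eta qw)$, so \eqref{bezoutsum} shows that there are at least $(1-O(\eta))qw/2$ clean points. By averaging, some component $C$ of $W$, of degree $d$, contains at least $(1-O(\eta))qd/2$ of them. These form the set $\mathcal P$.
\end{proof}

Let $B$ be the set of $a \in A$ such that $L_a$ contains at least $d/4$ points of $\mathcal P$. No line $L_a$ contains more than $d/2$ of them, and therefore
\begin{equation} \label{Blarge}
|B| \geq (1-O(\eta))q.
\end{equation}

\subsection{A second structure lemma: an equation for the conjugates}

From now on we set $z=1$. Fix the constants
\[
n=100, \qquad r=2n^2, \qquad E=10^7.
\]
For $a \in \F_q^2$, write $\bar a=(\bar x_a,\bar y_a)$.

\begin{Lemma} \label{lem:equation}
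Suppose that $d \geq 3$. Then there is an irreducible polynomial $\Theta(X,Y;m,t)$ over $\F$, of degree at most $r$ in $(X,Y)$ and of degree $e=O(\eta p)$ in $(m,t)$, such that $\ell_a$ divides $\Theta(\bar a;m,t)$ for all $a \in B$.
\end{Lemma}

\begin{proof}
Let $G(m,t)=0$ be the equation of $C$ and let $K=\F(C)$. At a point $P \in \mathcal P$ the tangent is some $L_a$, so $G_t(P) \neq 0$ and $m-m(P)$ is a local parameter. Thus $m$ is a separating variable. We write $'$ for the derivation $d/dm$ of $K$, whose kernel is $K^p$. Define
\[
\xi=-t'=G_m/G_t, \qquad \zeta=t+m\xi.
\]
These are the coordinates of the tangent line, so
\begin{equation} \label{gauss}
(\xi(P),\zeta(P))=a \qquad \text{for all } P \in \mathcal P \cap L_a.
\end{equation}
Since $I_P(C,L_a)=2$ and $p$ is odd, $\xi'=-t''$ is non-zero.

\begin{Claim} \label{claim:conic}
There is an absolutely irreducible quadratic polynomial $Q \in K^p[x,y]$ with $Q(\xi,\zeta)=0$.
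\end{Claim}

\begin{proof}[Proof of Claim]
The curve $C$ has more than $d^2$ rational points, so it coincides with its Frobenius conjugate and is defined over $\F_q$. The bound in Theorem \ref{thm:SV} is $(2/5+O(\eta))qd$, which is smaller than $|\mathcal P|$. Hence the point $(m,t) \in K^2$ lies on a conic defined over $K^p$.

If this conic were singular, it would split into lines over a separable extension of $K^p$. The elements of this extension are constants for the extended derivation, and a linear relation between $1,m,t$ with constant coefficients contradicts $t'' \neq 0$. So the conic is smooth. Differentiating its equation shows that its tangent at $(m,t)$ has slope $t'$. Therefore $(\xi,\zeta)$ lies on the dual conic.
\end{proof}

For $\Phi \in \F[x,y,m,t]$ and $a \in B$, let $\omega_a(\Phi)$ be the exponent of $\ell_a$ in $\Phi(a;m,t)$, taken to be $\infty$ if this polynomial is zero.

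\begin{Claim} \label{claim:aux}
There is a non-zero polynomial $\Phi$, of degree at most $n$ in $(x,y)$ and at most $Ed$ in $(m,t)$, such that $\omega_a(\Phi) \geq E$ for all $a \in B$.
\end{Claim}

\begin{proof}[Proof of Claim]
Write $\Phi=\sum_{\alpha+\beta \leq n} \Phi_{\alpha\beta}(m,t)x^\alpha y^\beta$. There are more than $n^2E^2d^2/4=2500E^2d^2$ unknown coefficients. We require that
\begin{equation} \label{auxcond}
\sum_{\alpha,\beta} (\partial_t^i \Phi_{\alpha\beta}) \cdot (\xi^\alpha \zeta^\beta)^{(l)}=0 \quad \text{in } K, \qquad 0 \leq i<5E, \quad 0 \leq l \leq 2n.
\end{equation}
By induction on $l$, the derivative $(\xi^\alpha\zeta^\beta)^{(l)}$ is a polynomial of degree at most $(n+2l)d$ divided by $G_t^{n+2l}$. After multiplication by $G_t^{5n}$, each equation in \eqref{auxcond} says that a polynomial of degree at most $(E+5n)d$ vanishes modulo $G$. This amounts to at most $2Ed^2$ linear conditions over $\F$. The total is at most $5E \cdot 201 \cdot 2Ed^2=2010E^2d^2$, so there is a non-zero solution.

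Let square brackets denote the reduction map $\F[x,y,m,t] \to K[x,y]$. The Taylor map $\phi \mapsto \sum_{l \leq 2n}\phi^{(l)}u^l/l!$ is a ring homomorphism $K \to K[u]/(u^{2n+1})$ which fixes $K^p$. Consider the homomorphism of $K$-algebras
\[
K[x,y] \to K[u]/(u^{2n+1})
\]
which sends $x$ and $y$ to the Taylor expansions of $\xi$ and $\zeta$. It is onto, because $\xi' \neq 0$. It kills $Q$ by Claim \ref{claim:conic}, and it kills $[\partial_t^i\Phi]$ by \eqref{auxcond}. A conic and a curve of degree at most $n$ with no common component meet in a scheme of length at most $2n$. Therefore $Q$ divides $[\partial_t^i\Phi]$ for all $i<5E$.

The ideal $(Q)$ is preserved when $'$ is applied to coefficients, and $[\partial_m R]=[R]'-t'[\partial_tR]$ for every polynomial $R$. By induction on $j$, it follows that $Q$ divides $[\partial_m^j\partial_t^i\Phi]$ whenever $i+j<5E$. Substitute $(x,y)=(\xi,\zeta)$ and evaluate at $P \in \mathcal P \cap L_a$. By \eqref{gauss}, and since $p>5E$, the polynomial $\Phi(a;m,t)$ has multiplicity at least $5E$ at $P$. If $a \in B$ and $s=\omega_a(\Phi)$ is finite, we divide by $\ell_a^s$ and count zeros on $L_a$ to obtain $(5E-s)d/4 \leq Ed$. Thus $s \geq E$.
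\end{proof}

Say that a polynomial is \emph{$s$-rich} if $\omega_a \geq s$ for $\Omega(q)$ points $a \in B$. We use this notion a bounded number of times, and its implied constants do not depend on $\eta$.

\begin{Claim} \label{claim:descent}
There is an irreducible $1$-rich polynomial $\Psi$, of degree at most $r$ in $(x,y)$ and $O(d)$ in $(m,t)$, such that $\partial_m\Psi=\partial_t\Psi=0$.
\end{Claim}

\begin{proof}[Proof of Claim]
The function $\omega_a$ is additive on products, the polynomials with $\omega_a \geq s$ form an ideal, and $\partial_m$ and $\partial_t$ lower $\omega_a$ by at most one. Every polynomial below has degree $O(d)$ in $(m,t)$. If such a polynomial is non-zero and involves neither $x$ nor $y$, then it has only $O(\eta q)$ linear factors, and so it is not $1$-rich. By pigeonholing, a non-zero $s$-rich polynomial of degree at most $k$ in $(x,y)$ therefore has an irreducible $(s/k)$-rich factor which involves $x$ or $y$.

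Take such a factor $\Psi_1$ of $\Phi$. It is $10^5$-rich. We are done unless $\partial\Psi_1 \neq 0$ for some $\partial \in \{\partial_m,\partial_t\}$, and in that case $\Psi_1$ and $\partial\Psi_1$ are coprime. Let $R$ be their resultant with respect to $y$ if $\Psi_1$ involves $y$, and let $R=\Psi_1$ otherwise. Then $R$ is a non-zero element of $\F[x,m,t]$ of degree at most $r$ in $x$. It lies in the ideal $(\Psi_1,\partial\Psi_1)$, so it is $(10^5-1)$-rich.

Since $r=2 \cdot 10^4$, the polynomial $R$ has an irreducible $2$-rich factor $\Psi$ which involves $x$. If $\partial\Psi \neq 0$ for some $\partial \in \{\partial_m,\partial_t\}$, then the resultant of $\Psi$ and $\partial\Psi$ with respect to $x$ is a non-zero $1$-rich element of $\F[m,t]$. We have seen that this is impossible.
\end{proof}

Only powers of $m^p$ and $t^p$ occur in $\Psi$, so there is a polynomial $\Theta$ with
\[
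\Psi(X^p,Y^p;m,t)=\Theta(X,Y;m,t)^p.
\]
We recover $\Psi$ from $\Theta$ by raising the coefficients to the power $p$ and substituting $m^p,t^p$ for $m,t$. Hence $\Theta$ is irreducible, its degree in $(X,Y)$ is at most $r$, and its degree in $(m,t)$ is $e=O(d/p)=O(\eta p)$. Because $q=p^2$, we have $\Psi(a;m,t)=\Theta(\bar a;m,t)^p$ for all $a \in \F_q^2$.

It remains to pass from $\Omega(q)$ points of $B$ to all of them. The function $G_t^r\Psi(\xi,\zeta;m,t)$ on $C$ is given by a polynomial of degree $O(d)$. By \eqref{gauss}, it vanishes at $\Omega(qd)$ points of $\mathcal P$. Since $d=O(\eta q)$, B\'ezout's theorem shows that it vanishes on all of $C$. Using \eqref{gauss} again, for every $a \in B$ the polynomial $\Theta(\bar a;m,t)$ has at least $d/4>e$ zeros on $L_a$. It is therefore divisible by $\ell_a$.
\end{proof}

\subsection{Finding the surface}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
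The map $a \mapsto (a,\bar a)$ extends to a linear isomorphism $\F_p^4 \otimes \F \to \F^4$. We use it to give $\mathbb A^4$ the coordinates $(x,y,X,Y)$, and regard $B$ as a subset of this space.

By \eqref{Blarge}, it is enough to find an irreducible surface over $\F$ of degree at most $D=4r^2$ which contains all but $O(\eta q)$ points of $B$. Such a surface must be defined over $\F_p$. Otherwise its $\F_p$-points would lie in its intersection with its Frobenius conjugate, and there would be only $O(p)$ of them. It is also enough to find an irreducible curve $\Gamma$ of degree at most $r$ in the $(x,y)$-plane containing all but $O(\eta q)$ points of $B$, since we can then take the product of $\Gamma$ and its conjugate.

If $d=2$, the dual conic of $C$ is such a curve. So suppose that $d \geq 3$ and take $\Theta$ from Lemma \ref{lem:equation}. If $e=0$, the conjugate of $\Theta(X,Y)=0$ is such a curve. We may therefore assume that $1 \leq e<p$. Define
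\[
\mathcal V=\{(x,y,X,Y) \in \F^4 : \Theta(X,Y;m,y-xm)=0 \text{ in } \F[m]\},
\]
so that $B \subset \mathcal V$. Call $(X,Y)$ \emph{exceptional} if $\Theta(X,Y;m,t)$ is the zero polynomial in $m,t$. Since $\Theta$ is irreducible, there are $O(1)$ exceptional points, and at most one point of $B$ lies over each. We discard the components of $\mathcal V$ which lie over an exceptional point. The other fibres of the projection to the $(X,Y)$-plane are finite. So every remaining component has dimension at most two, and those of dimension two dominate this plane.

\begin{Claim} \label{claim:small}
The components of dimension at most one contain $O(\eta q)$ points of $B$.
\end{Claim}

\begin{proof}[Proof of Claim]
Embed $\mathbb P^2 \times \mathbb P^2$ by forms of bidegree $(e,r)$. The image has degree $6e^2r^2$, and $\mathcal V$ is an open subset of a linear section of it. By the refined B\'ezout theorem \cite[Example 8.3.1]{Ful}, the degrees of the components of $\mathcal V$ in this embedding have sum at most $6e^2r^2$. In particular, there are $O(e^2)$ isolated points.

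Let $Z$ be a component of dimension one. Its degree is $ed_1+rd_2$, where $d_1$ and $d_2$ are its intersection numbers with the pullbacks of lines from the two factors. The functions $X-x^p$ and $Y-y^p$ vanish on $B$. If one of them is non-zero on $Z$, then
\[
|Z \cap B| \leq pd_1+d_2 \leq \frac pe \deg Z.
\]
These bounds add up to $O(ep)=O(\eta q)$.

Suppose instead that $X=x^p$ and $Y=y^p$ on $Z$. Let $\partial$ be a non-zero derivation of $\F(Z)$ over $\F$. Then $\partial X=\partial Y=0$, so $\partial x$ and $\partial y$ are not both zero. The polynomials $g_i=(\partial_t^i\Theta)(X,Y;m,y-xm) \in \F(Z)[m]$ satisfy
\[
g_0=0, \qquad \partial g_i=(\partial y-m\,\partial x)\,g_{i+1}.
\]
Hence they all vanish. Since $e<p$, Taylor's formula gives $\Theta(X,Y;m,t)=0$ in $\F(Z)[m,t]$. Thus $Z$ lies over an exceptional point, and was discarded.
\end{proof}

It follows that there is a component $\Sigma$ of dimension two. Its function field is a finite extension of $\F(X,Y)$. For all but finitely many $m_0 \in \F$, the element $y-xm_0$ is a root of the non-zero polynomial $\Theta(X,Y;m_0,t)$, which has degree less than $p$. So the extension is separable. The conjugates of $t+xm-y$ over $\F(X,Y)$ are distinct linear factors of $\Theta$, and $\Theta$ is irreducible in $\F(X,Y)[m,t]$ by Gauss's lemma. Therefore
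\begin{equation} \label{norm}
\Theta=\theta(X,Y) \cdot \operatorname{Norm}_{\F(\Sigma)/\F(X,Y)}(t+xm-y)
\end{equation}
for some $\theta \in \F(X,Y)$. In particular, $\Theta$ determines $(x,y)$ up to conjugacy over $\F(X,Y)$, so $\Sigma$ is the only remaining component of dimension two. By Claim \ref{claim:small}, it contains all but $O(\eta q)$ points of $B$.

We still have to bound a degree. Let $S$ be a smooth projective model of $\Sigma$ on which $(x,y)$ and $(X,Y)$ define morphisms $\pi_1,\pi_2:S \to \mathbb P^2$, and let $H_i$ be the pullback of the class of a line under $\pi_i$. Then $H_2^2 \geq 1$. For $i=0,1$, take a general line $\lambda_i$ with equation $t_i+xm_i-y=0$. By \eqref{norm}, the function
\[
\Theta(X,Y;m_0,t_0)/\Theta(X,Y;m_1,t_1)
\]
has divisor $\pi_{2*}\pi_1^*\lambda_0-\pi_{2*}\pi_1^*\lambda_1$. The two terms have no common component, because the divisors $\pi_1^*\lambda$ move without base points. Hence
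\[
H_1 \cdot H_2=\deg \pi_{2*}\pi_1^*\lambda_0 \leq r.
\]
If $\pi_1$ is dominant then $H_1^2 \geq 1$, and the Hodge index theorem gives $H_1^2H_2^2 \leq (H_1\cdot H_2)^2 \leq r^2$. The affine linear functions on $\mathbb A^4$ give sections of $H_1+H_2$, so
\[
\deg \Sigma \leq (H_1+H_2)^2 \leq 4r^2,
\]
and $\Sigma$ is the surface we want. Otherwise the image of $\pi_1$ is an irreducible curve $\Gamma$. The divisor $\pi_1^*\lambda_0$ then contains $\deg \Gamma$ general fibres, none of which is contracted by $\pi_2$. So $\deg \Gamma \leq H_1 \cdot H_2 \leq r$, and $\Gamma$ is a curve of the required kind.
\end{proof}

\section{Bounding and counting arcs}

We can now construct the planes. A \emph{spread} of $\F_p^4$ is a family of $q+1$ two-dimensional subspaces which partition the non-zero vectors. The cosets of its members are the lines of an affine plane of order $q$, and we let $\Pi$ be the projective completion. The Desarguesian spread consists of the subspaces $x=0$ and $y=mx$ of $\F_q^2$.

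For $u \in \F_q$ and $\rho \in \F_p^*$, the \emph{circle} with parameters $(u,\rho)$ is $\{m \in \F_q: \N(m-u)=\rho\}$. The $p+1$ subspaces $y=mx$ with $m$ on this circle partition the non-zero solutions of $\N(y-ux)=\rho\N(x)$. So do the $p+1$ subspaces
\begin{equation} \label{newlines}
y=ux+v\bar x, \qquad \N(v)=\rho.
\end{equation}
To \emph{reverse} the circle is to replace the first family by the second. Reversing any collection of pairwise disjoint circles produces a spread \cite{Bruck}. Note that each subspace in \eqref{newlines} determines $(u,\rho)$.

\begin{Lemma} \label{lem:circles}
Suppose that $p$ is sufficiently large with respect to $i$. Given $i$ circles and $u \in \F_q$, there are at least $2^{-i-1}p$ values of $\rho$ for which the circle $(u,\rho)$ is disjoint from all of them.
\end{Lemma}

\begin{proof}
Suppose that $m$ lies on the circles $(u,\rho)$ and $(u',\rho')$, and put $s=(m-u')\overline{(u-u')}$. Then
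\[
(s-\bar s)^2=\bigl(\rho'+\N(u-u')-\rho\bigr)^2-4\rho'\N(u-u').
\]
The left side is not the square of an element of $\F_p^*$, since conjugation changes the sign of $s-\bar s$. The right side is a monic quadratic in $\rho$. So it suffices that $i$ given monic quadratics $\Delta_1,\dots,\Delta_i$ all take non-zero square values at $\rho$. If $\chi$ is the quadratic character, the number of such $\rho \in \F_p^*$ is
\[
2^{-i}\sum_{\rho \in \F_p}\prod_{l=1}^i\bigl(1+\chi(\Delta_l(\rho))\bigr)+O_i(1).
\]
Expand the product. The constant term contributes $2^{-i}p$. A product of some of the $\Delta_l$ contributes a non-negative amount if it is a square, and $O_i(\sqrt p)$ otherwise, by Weil's bound for character sums.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Take $D$ from Theorem \ref{thm:structure} and put $j=D'+1$, with $D'$ as in \eqref{fewsurfaces}. Say that a circle \emph{catches} $\Sigma \in \mathcal S_D$ if one of its subspaces \eqref{newlines} is good for $\Sigma$. By Lemma \ref{lem:super}, each surface is caught by all but $O(p^2)$ circles.

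We choose $j$ pairwise disjoint circles in turn. By Lemma \ref{lem:circles}, there are at least $2^{-j}p^3$ choices at each step. By averaging, one of them catches all but a proportion $O(1/p)$ of the surfaces not yet caught. After $j$ steps, the number of surfaces left is $O(p^{D'-j})<1$. So every member of $\mathcal S_D$ is caught.

Let $\delta$ be given by Theorem \ref{thm:structure} for $\epsilon=\kappa/3$, and set $c_1=\delta/4$. Consider any spread which contains the subspaces \eqref{newlines} of our $j$ circles and has at most $c_1q$ members outside the Desarguesian spread. We show that its plane $\Pi$ satisfies $M(\Pi) \leq (1-c_1)q$.

Suppose not. Then $\Pi$ has an arc $A \subset \F_q^2$ with $(1-c_1)q-2 \leq |A| \leq q$. Each parallel class of $\Pi$ joins at most $q/2$ pairs of $A$. The number of Desarguesian lines meeting $A$ exactly twice is therefore at least
\[
\binom{|A|}{2}-\frac{c_1q^2}{2} \geq (1-\delta)\frac{q^2}{2}.
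\]
Theorem \ref{thm:structure} gives a surface $\Sigma$ containing at least $(1-\epsilon)q$ points of $A$.

Every three-dimensional subspace of $\F_p^4$ contains a member of the spread, as otherwise it would have only $(q+1)(p-1)<p^3-1$ non-zero vectors. So an affine hyperplane over $\F_p$ is covered by $p$ lines of $\Pi$, and contains at most $2p$ points of $A$. Since the affine span of $\Sigma$ is defined over $\F_p$, it follows that $\Sigma \in \mathcal S_D$.

Some member of the spread is therefore good for $\Sigma$. This gives $\kappa q$ parallel lines of $\Pi$, each containing at least three points of $\Sigma(\F_p)$, and hence a point of $\Sigma(\F_p) \setminus A$. On the other hand, $|\Sigma(\F_p)| \leq (1+\epsilon)q$ by Theorem \ref{thm:LW}, so $|\Sigma(\F_p) \setminus A| \leq 2\epsilon q<\kappa q$. This is a contradiction.

It remains to count the planes. Put $c_2=\min\{c_1/2,2^{-j-1}\}$. By Lemma \ref{lem:circles}, there are $\lfloor c_2p \rfloor$ circles with $u=0$ which are disjoint from our $j$ circles, and they are disjoint from each other. Reversing any subset of them, together with the $j$ circles, gives a spread of the kind just considered. The resulting planes are not Desarguesian, so two of them are isomorphic only if their spreads are equivalent under $\mathrm{GL}_4(\F_p)$, see \cite{Lun}. We obtain at least $2^{\lfloor c_2p \rfloor}p^{-16}$ isomorphism classes, and the theorem follows with $c=c_2/2$.
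\end{proof}

Next we count arcs. We need containers like those of \cite{BRN} in an arbitrary plane, and we obtain them from Nenadov's version \cite{Nen} of the Kleitman--Winston argument.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The lower bound counts the subsets of a largest arc. For the upper bound, put $f=\lceil \sqrt q \rceil$ and $\gamma=q^{-1/4}$. There are $2^{o(q)}$ arcs with fewer than $f$ points. Given any other arc $A$, choose $F \subset A$ with $|F|=f$. Define a graph on the points outside $F$ by joining two points when their line meets $F$. Then $A \setminus F$ is an independent set.

Let $S$ be a set of at least $(1+\gamma)(q+1)$ vertices. By convexity, each point of $F$ is collinear with at least
\[
\frac{|S|}{2}\left(\frac{|S|}{q+1}-1\right) \geq \frac{\gamma|S|^2}{4(q+1)}
\]
pairs from $S$. Each pair arises from at most two points of $F$. So some vertex of $S$ has at least $q^{-3/4}|S|/8$ neighbours in $S$.

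Start with $S$ equal to the whole vertex set. While $|S| \geq (1+\gamma)(q+1)$, take a vertex of largest degree within $S$, breaking ties by a fixed order, and delete it from $S$. If it belongs to $A$, record it and delete its neighbours too. The set $R$ of recorded vertices has size $O(q^{3/4}\log q)$. The final set $S$ is determined by $F$ and $R$, and $A \subset F \cup R \cup S$. Thus $A$ lies in one of $2^{o(q)}$ containers, each of size at most $(1+o(1))q$.

From a container of size $s$, remove disjoint collinear triples until an arc remains. The number $i$ of triples removed is at least $(s-M(\Pi))/3$. An arc contains none of these triples, so the number of arcs in the container is at most
\[
2^s\left(\frac78\right)^i \leq 2^s\left(\frac78\right)^{(s-M(\Pi))/3}.
\]
The right side increases with $s$, and summing over the containers gives the upper bound. The last assertion holds because $\frac13\log_2\frac87>\frac1{20}$.
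\end{proof}

Finally, we show that Theorem \ref{thm:main1} cannot be proved with concentric circles. An \emph{Andr\'e plane} of order $p^2$ is obtained by reversing any collection of circles with $u=0$. The arc below is an intersection of two Hermitian curves, as in Kestenband's construction \cite{Kes}.

\begin{Proposition} \label{prop:andre}
Every Andr\'e plane of order $q=p^2$ contains an arc of size $q-\sqrt q+1$.
\end{Proposition}

\begin{proof}
Choose $\alpha,\beta \in \F_p$ such that $g(\mu)=\mu^3-\alpha\mu^2+\beta\mu-1$ has no root in $\F_p$. This is possible, since each of the $p-1$ potential roots excludes $p$ pairs $(\alpha,\beta)$. Define
\[
A=\{(x,y) \in \F_q^2 : \N(x)=\Tr(y)+\alpha, \ \N(y)=\Tr(x)+\beta\}.
\]
A vertical line meets $A$ at most twice, because the trace and norm of $y$ are then fixed. Every other affine line has the form $y=mw+b$, where $w=x$ or $w=\bar x$. Put $\mu=\N(m)$. On this line, eliminating $\N(w)$ from the two equations gives
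\[
\Tr\bigl((m(\mu+\bar b)-1)w\bigr)=\beta-\mu\alpha-\mu\Tr(b)-\N(b).
\]
If $m(\mu+\bar b) \neq 1$, then $w$ is confined to an $\F_p$-line, on which the first equation of $A$ has at most two solutions. Otherwise, taking norms shows that the right side equals $g(\mu)/\mu \neq 0$, and there are no solutions. So $A$ is an arc.

Let $\psi$ be a non-trivial additive character of $\F_p$. For $s \in \F_p^*$ and $u \in \F_p$, we have $\sum_{x \in \F_q}\psi(s\N(x)-u\Tr(x))=-p\,\psi(-u^2/s)$. Detecting the two equations with $\psi$, and then substituting $s=-\mu u$, gives
\[
|A|=q+\sum_{s,u \in \F_p^*}\psi\left(-\frac{u^2}{s}-\frac{s^2}{u}-s\alpha-u\beta\right)=q+\sum_{\mu,u \in \F_p^*}\psi\left(-\frac{ug(\mu)}{\mu}\right)=q-(p-1). \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves, Volume I}, Springer, 1985.

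\bibitem{BB} S. Bagchi and B. Bagchi, Triple arrays from ovals in finite projective planes, arXiv:2607.20275.

\bibitem{BC} S. Ball and B. Csajb\'ok, On sets of points with few odd secants, arXiv:1711.10876.

\bibitem{BL} S. Ball and M. Lavrauw, Planar arcs, \emph{J. Combin. Theory Ser. A} 160 (2018), 261--287.

\bibitem{BHJ} S. G. Barwick, A. M. W. Hui and W.-A. Jackson, Inherited conics in Andr\'e planes of odd order, arXiv:2606.11763.

\bibitem{BRN} K. Bhowmick and O. Roche-Newton, Counting arcs in $\mathbb F_q^2$, arXiv preprint, 2022.

\bibitem{BKNS} A. Blokhuis, I. Kov\'acs, G. P. Nagy and T. Sz\H{o}nyi, Inherited conics in Hall planes, arXiv:1805.09984.

\bibitem{Bose} R. C. Bose, Mathematical theory of the symmetrical factorial design, \emph{Sankhy\=a} 8 (1947), 107--166.

\bibitem{Bruck} R. H. Bruck, Construction problems of finite projective planes, in \emph{Combinatorial Mathematics and its Applications}, Univ. North Carolina Press, 1969, 426--514.

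\bibitem{CLNZ} Y. Chen, X. Liu, J. Nie and J. Zeng, Random Tur\'an and counting results for general position sets over finite fields, arXiv preprint, 2023.

\bibitem{Ful} W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie, \emph{Publ. Math. IH\'ES} 28 (1966).

\bibitem{Kes} B. C. Kestenband, Unital intersections in finite projective planes, \emph{Geom. Dedicata} 11 (1981), 107--117.

\bibitem{KV} J. H. Kim and V. H. Vu, Small complete arcs in projective planes, \emph{Combinatorica} 23 (2003), 311--363.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{Lun} H. L\"uneburg, \emph{Translation Planes}, Springer, 1980.

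\bibitem{Nen} R. Nenadov, The number of arcs in $\mathbb F_q^2$ of a given cardinality, arXiv:2410.21818.

\bibitem{PRS} T. Penttila, G. F. Royle and M. K. Simpson, Hyperovals in the known projective planes of order 16, \emph{J. Combin. Des.} 4 (1996), 59--65.

\bibitem{PS} A. Polishchuk and D. A. Spielman, Nearly-linear size holographic proofs, \emph{Proc. 26th ACM Symposium on Theory of Computing} (1994), 194--203.

\bibitem{Segre} B. Segre, Ovals in a finite projective plane, \emph{Canad. J. Math.} 7 (1955), 414--416.

\bibitem{Segre2} B. Segre, Introduction to Galois geometries, \emph{Atti Accad. Naz. Lincei Mem.} 8 (1967), 133--236.

\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, Weierstrass points and curves over finite fields, \emph{Proc. London Math. Soc.} 52 (1986), 1--19.

\bibitem{Vol} J. F. Voloch, Arcs in projective planes over prime fields, \emph{J. Geom.} 38 (1990), 198--200.

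\end{thebibliography}

\end{document}
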